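# Counting Wildly Ramified Local Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne conjectured that the number of irreducible $\ell$-adic local systems on a curve over $\mathbb F_{q^m}$ with prescribed local monodromies has the form $\sum\nu_j\beta_j^m$. We prove this for arbitrary wild ramification, in every rank, genus and characteristic, when the monodromies are in general position and $\mathbb F_q$ is large enough to split them. The main step extends the construction underlying the complexes of Lusztig and Gérardin on $GL_n(\overline{\mathbb F}_q[\varepsilon]/(\varepsilon^r))$ to an arbitrary representation of inertia. For generic monodromies we also identify the count with a count of irregular Higgs bundles.

## 1. Introduction

This paper uses sheaves on $G_r=GL_n(\overline{\mathbb F}_q[\varepsilon]/(\varepsilon^r))$ to count local systems on curves. Lusztig [Lu] attached a complex on $G_r$ to a generic character of the diagonal torus. Kim [Ki] identified it with a geometric form of a character of Gérardin [Ge], and Bezrukavnikov and Chan [BC] proved that it is an intersection cohomology complex. Both complexes are induced from a rank one local system on the unit group of an algebra of matrices. Each describes a representation of $G_r(\mathbb F_{q^m})$ for all $m$ at once. We construct a local system of this kind for an arbitrary representation of an inertia group. We show that it detects that representation, through the local Langlands correspondence, over every $\mathbb F_{q^m}$.

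Such uniformity in $m$ is what the following problem requires. Let $N(m)$ be the number of irreducible rank $n$ local systems on a punctured curve, with given local monodromies, that are fixed by the $m$-th power of Frobenius. Deligne [De] conjectured that $N(m)$ obeys a Lefschetz formula, although these local systems are not known to be the points of a variety. The conjecture is known in the following cases.

- Without ramification: Drinfeld [Dr] in rank two, and H. Yu [Y1] in every rank.
- With principal unipotent monodromy at two or more places: Deligne and Flicker [DF].
- For split tame monodromies in general position: Arinkin (see [De]).
- For tame monodromies in rank two, and for generic tame monodromies: H. Yu [Y2], [Y3].

For wild ramification we know of earlier results only in rank one and for rigid examples, such as the Kloosterman sheaves of [HNY].

Here we prove the Lefschetz formula with no restriction on the wild ramification or on the characteristic. Two hypotheses remain. The monodromies must be in general position, which is automatic if one of them is irreducible. They must also be split, which holds after a finite extension of $\mathbb F_q$. We obtain the leading term in genus at least two. We do not address Deligne's prediction for $\sum\nu_j$.

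The global part of the proof follows Arinkin's argument, with the notion of relevant point from [HNY]. The base change step uses an idea of Kottwitz [Ko], and Section 4 is close to Boyarchenko's norm maps for algebra groups [Bo].

## 2. Notations and the main theorem

Let $k=\mathbb F_q$ with $q>2$, and let $k_m=\mathbb F_{q^m}$. A subscript $m$ denotes extension of scalars to $k_m$, and $\mathrm{Fr}$ denotes Frobenius. We fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$.

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and let $S\subset X(k)$. For $s\in S$ let $F_s$ be the local field, $\mathfrak o_s$ its ring of integers, and $I_s\subset W_s$ its inertia and Weil groups. We fix $n$-dimensional representations of the groups $I_s$ with open kernel,
$$R_s=\bigoplus_i\tau_{s,i}^{\oplus a_{s,i}},$$
where the $\tau_{s,i}$ are irreducible and distinct. Let $c(R_s)$ be the Artin conductor of $R_s\otimes R_s^\vee$.

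Let $\mathcal E$ be the set of isomorphism classes of irreducible lisse $\overline{\mathbb Q}_\ell$-sheaves of rank $n$ on $(X-S)_{\bar k}$ whose restriction to each $I_s$ has semisimplification $R_s$. Let $N(m)$ be the number of elements of $\mathcal E$ fixed by $\mathrm{Fr}^m$.

**Definition 1.** We call $R=(R_s)$ *split* if each $\tau_{s,i}$ extends to $W_s$. In this case class field theory turns the determinant of a subrepresentation $R'\subset R_s$ into a character of $\mathfrak o_s^\times$. We write $\delta(R')$ for its restriction to $k^\times$. We say that $R$ is *in general position* if $\prod_s\delta(R'_s)\ne1$ for all subrepresentations $R'_s\subset R_s$ of a common dimension $n'$ with $0<n'<n$.

Both conditions persist over $k_m$. If $N(m)\neq0$ for some $m$, then $R$ becomes split over a finite extension of $k$. We put
$$D=n^2(g-1)+1+\frac12\sum_{s\in S}\Big(c(R_s)+\sum_i a_{s,i}(a_{s,i}-1)\Big).$$

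**Theorem 2.** *Suppose that $R$ is split and in general position.*

*(a) There are finitely many varieties $Z_Q$ over $k$ and signs $\epsilon_Q$ such that*
$$N(m)=\sum_Q\epsilon_Q\,|Z_Q(k_m)|\qquad\text{for all }m\ge1.$$
*If all $a_{s,i}=1$, there is one variety and its sign is $+1$. In particular $N(m)=\sum_j\nu_j\beta_j^m$, with $\nu_j\in\mathbb Z$ and Weil $q$-integers $\beta_j$.*

*(b) A formula $\sum_j\nu_j\beta_j^m$ also holds if one prescribes the restrictions to the groups $I_s$, and not only their semisimplifications.*

*(c) If $g\ge2$ and $\prod_s\delta(R_s)=1$, then $N(m)=q^{mD}(1+O(q^{-m/2}))$.*

By class field theory, the condition on $\delta$ in (c) is necessary for $N(m)$ to be nonzero.

## 3. Strategy to prove the main theorem

We first fix one point of $S$ and drop it from the notation. Thus $R=\bigoplus_{i=1}^t\tau_i^{\oplus a_i}$. Put $n_i=\dim\tau_i$, and let $\varepsilon$ be a uniformizer of $F$. Using the local Langlands correspondence [LRS], choose a unitary supercuspidal representation $\pi_i$ of $GL_{n_i}(F)$ whose parameter extends $\tau_i$.

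The irreducible representations of $GL_n(F)$ whose parameters restrict to $R$ on inertia form a Bernstein block, the *block of $R$*. Its tempered members are the products
$$\Pi=\mathrm{St}_{b_1}(\pi_{i_1}\chi_1)\times\dots\times\mathrm{St}_{b_u}(\pi_{i_u}\chi_u)\tag{1}$$
of generalized Steinberg representations. Here the $\chi_j$ are unitary and unramified, and $\sum_{i_j=i}b_j=a_i$. The $b_j$ are the sizes of the Jordan blocks of the monodromy operator.

Let $H=\prod_iGL_{a_i}$. Replacing each $\pi_i$ by the trivial character of $F^\times$ gives a bijection $\Pi\mapsto\Pi^\flat$ onto the Iwahori-spherical tempered representations of $H(F)$. Let $\mathrm{St}_\Pi$ be the representation of $H(k)$ parabolically induced from the Steinberg representation of $\prod_jGL_{b_j}(k)$. If $Q\subset H$ is a standard parabolic subgroup and $K_Q\subset H(F)$ is the corresponding parahoric, then $\dim(\Pi^\flat)^{K_Q}=\dim\mathrm{St}_\Pi^{Q}$.

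We give integral matrices additive volume one, and use the Haar measure $|\det x|^{-n}dx$ on $GL_n(F)$, and likewise on $H(F)$. The explicit Plancherel formula for general linear groups states that on the block of $R$
$$d\mu_{GL_n}(\Pi)=q^{c(R)/2}\,d\mu_H(\Pi^\flat).\tag{2}$$
See [BHK], [AP], [HII], and also [HLo] for the local factors in characteristic $p$. Indeed, the Plancherel density is the absolute value of the adjoint gamma factor. The inertia invariants of the adjoint representation give the factor for $\Pi^\flat$, and their complement gives $q^{c(R)/2}$.

An *order* is an open compact $\mathfrak o$-subalgebra of a matrix algebra over $F$. Let $e_1,\dots,e_t$ be the block diagonal idempotents of $M_{n_1+\dots+n_t}(F)$. If an order $\mathfrak B$ contains them, we write $q^{-l_{ij}}$ for the volume of $e_i\mathfrak Be_j$.

**Definition 3.** Let $\mathfrak B$ be such an order and let $\lambda$ be a smooth character of $\mathfrak B^\times$. The pair $(\mathfrak B,\lambda)$ is *admissible* if

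1. $\mathfrak B/\operatorname{rad}\mathfrak B=\bigoplus_ike_i$;
2. $\pi_i$ contains the restriction of $\lambda$ to $(e_i\mathfrak Be_i)^\times$, for all $i$;
3. $l_{ij}+l_{ji}$ is the Artin conductor of $\tau_i\otimes\tau_j^\vee$, for all $i,j$.

Given such a pair, put
$$\mathfrak A=\operatorname{End}_{\mathfrak B}\Big(\bigoplus_i(e_i\mathfrak B)^{a_i}\Big)=\bigoplus_{i,j}\mathrm{Mat}_{a_i\times a_j}(e_i\mathfrak Be_j)\subset M_n(F).$$
Then $\mathfrak A/\operatorname{rad}\mathfrak A=\prod_iM_{a_i}(k)$. Let $\mathfrak A_Q$ be the preimage in $\mathfrak A$ of the Lie algebra of $Q$. In Section 4 we derive from $\lambda$ a character $\lambda_m$ of $\mathfrak A_m^\times$ for every $m$. For a representation $\Pi$ of $GL_n(F_m)$, let $\Pi^Q$ be the subspace on which $\mathfrak A_{Q,m}^\times$ acts by $\lambda_m$. The notation (1) and $\mathrm{St}_\Pi$ applies equally over $F_m$.

**Theorem 4.** *Admissible pairs exist. For every admissible pair, every $Q$ and every $m$, the following hold.*

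*(a) An irreducible representation $\Pi$ of $GL_n(F_m)$ with $\Pi^Q\ne0$ lies in the block of $R$.*

*(b) If $\Pi$ is tempered and lies in that block, then $\dim\Pi^Q=\dim\mathrm{St}_\Pi^{Q}$.*

We prove existence in Section 5 and the rest in Section 6. In Section 7 we show that automorphic functions transforming by the characters $\lambda_m$ are always cuspidal. The dimension of this space of functions therefore counts local systems. It also counts certain vector bundles with level structure, and in Section 8 we show that these are the points of a variety.

## 4. Norms of characters

Let $B$ be a finite-dimensional $k$-algebra, $\mathbf B^\times$ its connected algebraic group of units, and $\lambda$ a character of $B^\times$. For $y\in B_m^\times$, use Lang's theorem to write $y=x^{-1}\mathrm{Fr}(x)$. Put
$$\mathrm{Sh}(y)=\mathrm{Fr}^m(x)x^{-1}\in B^\times,\qquad\lambda_m(y)=\lambda(\mathrm{Sh}(y)).$$
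This is the Shintani norm. It is well defined up to conjugacy and functorial in $B$. It induces a bijection from $\mathrm{Fr}$-conjugacy classes to conjugacy classes that preserves the orders of stabilizers. Hence a class function $\varphi$ on $B^\times$ has the same average as $\varphi\circ\mathrm{Sh}$. The functions $\lambda_m$ are the trace functions of a rank one local system $\mathcal L$ on $\mathbf B^\times$, a summand of the direct image of $\overline{\mathbb Q}_\ell$ under the Lang map.

Since $q>2$, the group $K_1(B)$ is the abelianization of $B^\times$ [Va]. So $\lambda$ defines a character $\lambda^P$ of $\operatorname{Aut}_B(P)$ for every finitely generated projective right $B$-module $P$. These characters are compatible with direct sums and trivial on block unipotent automorphisms.

**Lemma 5.** *We have $\lambda_m(y)=\lambda^{B_m}(y)$, where $y$ acts on $B_m$ by left multiplication. Consequently $\lambda_m$ is a character, $(\lambda_m)_j=\lambda_{mj}$, and $(\lambda^P)_m=(\lambda_m)^{P_m}$.*

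*Proof.* Let $h=\mathrm{Sh}(y)$, so that $y\,\mathrm{Fr}(y)\cdots\mathrm{Fr}^{m-1}(y)=x^{-1}hx$. Let $T_y\in GL_m(B)$ be the automorphism $w\mapsto y\,\mathrm{Fr}(w)$ of the free $B$-module $B_m$. Over $\bar k$ it becomes a cyclic shift with entries $\mathrm{Fr}^i(y)$. Over $\bar k$ it is therefore conjugate to the cyclic shift $C_h\in GL_m(B)$ with entries $h,1,\dots,1$.

The centralizer of $C_h$ is the unit group of an algebra, hence connected. By Lang's theorem, $T_y$ and $C_h$ are conjugate in $GL_m(B)$. Writing $\lambda$ also for its extension to $GL_m(B)$, we get
$$\lambda^{B_m}(y)\,\lambda(T_1)=\lambda(T_y)=\lambda(C_1)\,\lambda(h).$$
The case $y=1$ gives $\lambda(T_1)=\lambda(C_1)$, and the formula follows. The remaining assertions are the transitivity and the Morita invariance of restriction of scalars on $K_1$. ∎

**Lemma 6.** *Let $C\to B_m$ be a homomorphism of finite-dimensional $k_m$-algebras. Then $\lambda_m$ is trivial on $C^\times$ if and only if the pullback of $\mathcal L$ to $\mathbf C^\times$ is geometrically trivial.*

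*Proof.* If the pullback is geometrically trivial, its trace function is constant, equal to $\lambda_m(1)=1$. Conversely, suppose that $\lambda_m$ is trivial on $C^\times$. By Lemma 5 and the functoriality of $\mathrm{Sh}$, every $\lambda_{mj}$ is trivial on $\mathbf C^\times(k_{mj})$. Chebotarev's theorem shows that the pullback is trivial. ∎

These constructions apply to a smooth character of the unit group of an order, through a finite quotient. In Section 3 the character of $\mathfrak A_m^\times$ is $(\lambda^P)_m$, with $P=\bigoplus(e_i\mathfrak B)^{a_i}$. We denote it simply by $\lambda_m$.

## 5. Existence of admissible pairs

We use the following results of Bushnell and Kutzko.

- By [BK1, Chapter 6], $\pi_i$ contains a maximal simple type $(J_i,\rho_i)$, with multiplicity one. The group $J_i$ is the unit group of an order $\mathfrak J_i$ with semisimple quotient $M_f(k')$, where $f[k':k]$ is the number of unramified characters fixing $\pi_i$. As $\tau_i$ is irreducible, this quotient is $k$.
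- By [BK3], the type $(\prod J_i,\bigotimes\rho_i)$ of $M=\prod GL_{n_i}(F)$ has a cover $(J,\rho)$ in $GL_{n_1+\dots+n_t}(F)$. In particular, for every parabolic $MN$ with opposite $M\bar N$, we have $J=(J\cap\bar N)(\prod J_i)(J\cap N)$. The representation $\rho$ extends $\bigotimes\rho_i$ and is trivial on $J\cap N$ and $J\cap\bar N$.
- By [BK2, Sections 7 and 8], a cover is a type. Its multiplicity in a representation equals the multiplicity of $\bigotimes\rho_i$ in the Jacquet module. Its restriction to an intermediate Levi subgroup is again a cover.

**Lemma 7.** *An admissible pair exists.*

*Proof.* We have $J_i=k^\times\times(1+\operatorname{rad}\mathfrak J_i)$. By Halasi's theorem on algebra groups [Ha], $\rho_i$ is induced from a character $\lambda_i$ of $\mathfrak B_i^\times$, for some open $k$-subalgebra $\mathfrak B_i\subset\mathfrak J_i$. An element acting in $\rho_i$ by a scalar fixes the inducing line, so it lies in $\mathfrak B_i^\times$. In particular $\mathfrak o\subset\mathfrak B_i$. Thus $\mathfrak B_i$ is a local order with residue field $k$, and $\pi_i$ contains $\lambda_i$.

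For $i\ne j$, let $L_{ij}$ be the set of matrices $x$ in the $(i,j)$ block with $1+x\in J$. It is a lattice and a $(\mathfrak B_i,\mathfrak B_j)$-bimodule. Taking commutators gives $L_{ij}L_{jh}\subset L_{ih}$ for distinct $i,j,h$.

Let $x\in L_{ij}$ and $y\in L_{ji}$. For a suitable parabolic, the $M$-component of $(1+x)(1+y)$ has entries $1+xy$ and $(1+yx)^{-1}$ in positions $i$ and $j$. So
$$\rho_i(1+xy)\otimes\rho_j(1+yx)^{-1}=1 .$$
Hence $1+xy$ acts by a scalar and lies in $\mathfrak B_i^\times$. This remains true when $x$ is multiplied by any element of $k$, so $xy\in\operatorname{rad}\mathfrak B_i$. Therefore
$$\mathfrak B=\bigoplus_i\mathfrak B_i\oplus\bigoplus_{i\neq j}L_{ij}$$
is an order satisfying condition 1.

By Gaussian elimination, $\mathfrak B^\times$ is generated by the groups $\mathfrak B_i^\times$ and $1+L_{ij}$. So it lies in $J$ and acts on the tensor product of the inducing lines by a character $\lambda$. This character satisfies condition 2. Since $J$ has the above decomposition for every parabolic with Levi factor $M$, each $J\cap N$ is a product of groups $1+L_{ij}$. Thus $[J:\mathfrak B^\times]=\dim\rho$, and $\rho$ is induced from $\lambda$.

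The $\tau_i$ are distinct, so $\lambda$ occurs exactly once in each irreducible representation in the block of $\bigoplus\tau_i$. It occurs in no other block. The Plancherel formula and (2) give
$$q^{\sum l_{ij}}(1-q^{-1})^{-t}=\operatorname{vol}(\mathfrak B^\times)^{-1}=q^{c(\oplus\tau_i)/2}(1-q^{-1})^{-t}.$$
The same reasoning applies to any subset of the indices, by restriction to an intermediate Levi subgroup. Subsets with one or two elements give condition 3. ∎

## 6. Admissible pairs over all extensions

We use local base change in characteristic $p$, in the following form [HL], [Le]. Let $\pi$ be a supercuspidal representation of $GL_n(F)$, with locally integrable character $\Theta_\pi$. Let $\Pi$ be the representation of $GL_n(F_m)$ whose parameter is the restriction of that of $\pi$. Then there is an operator $A$, intertwining $\Pi$ with its Frobenius twist, such that the distribution $\varphi\mapsto\operatorname{tr}(\Pi(\varphi)A)$ is a locally integrable function. Its value at $y$ is $\Theta_\pi(h)$ whenever $y\,\mathrm{Fr}(y)\cdots\mathrm{Fr}^{m-1}(y)$ is conjugate to a regular semisimple element $h\in GL_n(F)$.

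**Lemma 8.** *Let $\mathfrak C$ be an order. If $\pi$ contains a character $\lambda$ of $\mathfrak C^\times$, then $\Pi$ contains $\lambda_m$.*

*Proof.* Passing to the limit over finite quotients, $\mathrm{Sh}$ maps $\mathfrak C_m^\times$ to the conjugacy classes of $\mathfrak C^\times$ and preserves averages of integrable class functions. The elements $\mathrm{Sh}(y)$ and $y\,\mathrm{Fr}(y)\cdots\mathrm{Fr}^{m-1}(y)$ have the same characteristic polynomial. Let $p_m$ be the projector of $\Pi$ onto the $\lambda_m$-eigenspace. With Haar measures of total mass one,
$$\operatorname{tr}(p_mA)=\int_{\mathfrak C_m^\times}(\lambda^{-1}\Theta_\pi)(\mathrm{Sh}(y))\,dy=\int_{\mathfrak C^\times}\lambda(h)^{-1}\Theta_\pi(h)\,dh .$$
The right side is the multiplicity of $\lambda$ in $\pi$. So $p_m\ne0$. ∎

*Proof of Theorem 4.* Existence is Lemma 7. By Lemmas 5 and 8, the pair $(\mathfrak B_m,\lambda_m)$ is admissible over $F_m$. Conditions 1 and 3 persist because lengths and conductors do not change under unramified extension. So we may assume $m=1$. We consider all multiplicities $a_i\geq0$ together.

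*Step 1.* We show that for fixed $(a_i)$ and $Q$, it suffices to prove
$$\dim\Pi^Q\ge\dim\mathrm{St}_\Pi^Q\tag{3}$$
for all tempered $\Pi$ in the block of $R$.

By condition 3, the additive volume of $\mathfrak A$ is $q^{-c(R)/2}$. Hence $\operatorname{vol}(\mathfrak A_Q^\times)=q^{-c(R)/2}\operatorname{vol}(K_Q)$. Apply the Plancherel formula on $GL_n(F)$ and on $H(F)$, and use (2). This gives
$$\int_{\text{all tempered }\Pi}\dim\Pi^Q\,d\mu=\frac1{\operatorname{vol}(\mathfrak A_Q^\times)}=\frac{q^{c(R)/2}}{\operatorname{vol}(K_Q)}=\int_{\text{block of }R}\dim\mathrm{St}_\Pi^Q\,d\mu .$$
If (3) holds, it must be an equality almost everywhere. Both sides are independent of the characters $\chi_j$ in (1), so equality holds everywhere. This is (b).

Moreover, every other block contributes zero to the left side. Consider the idempotent of the Hecke algebra attached to $(\mathfrak A_Q^\times,\lambda)$. Its component in such a block is a self-adjoint idempotent whose value at $1$ is zero. That value is its squared $L^2$-norm, so the component vanishes. This is (a).

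*Step 2.* Let $\Pi^\circ$ be the $\lambda$-eigenspace of $1+\operatorname{rad}\mathfrak A$ in $\Pi$. After twisting by $\lambda^{-1}$, the action of $\mathfrak A^\times$ on it factors through $H(k)$, and $\Pi^Q=(\Pi^\circ)^{Q(k)}$.

Write (1) as $\Pi=\Delta_1\times\dots\times\Delta_u$. Take for the inducing parabolic $P$ the block triangular group of the decomposition $\bigoplus_j(e_{i_j}\mathfrak B)^{b_j}$. The functions supported on $P\mathfrak A^\times$ form the representation of $\mathfrak A^\times$ induced from $P\cap\mathfrak A^\times$. The character $\lambda$ is trivial on block unipotent elements. Taking eigenspaces, we find that $\Pi^\circ$ contains the representation of $H(k)$ parabolically induced from $\bigotimes_j\Delta_j^\circ$. Thus (3) holds for $\Pi$ and all $Q$ once each $\Delta_j^\circ$ contains the Steinberg representation.

*Step 3.* We prove this for $\Delta=\mathrm{St}_b(\pi_i\chi)$ by induction on $b$. Here $\mathfrak A=M_b(e_i\mathfrak Be_i)$ and $H=GL_b$. For $b=1$ it is condition 2.

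Let $b>1$, and let $Q_0$ be the Borel subgroup. The group $\mathfrak A_{Q_0}^\times$ has an Iwahori decomposition with respect to $GL_{n_i}(F)^b$, and $\lambda$ is trivial on its unipotent factors. By Jacquet's lemma, $\Delta^{Q_0}$ surjects onto the corresponding eigenspace of the Jacquet module. That module is a tensor product of unramified twists of $\pi_i$, so $\Delta^{Q_0}\ne0$.

Now let $Q\ne Q_0$. By induction and Step 2, the inequality (3) holds for all tempered representations in the block other than the twists of $\Delta$. For those twists it is trivial, because its right side is zero. So Step 1 applies and gives $\Delta^Q=0$. Finally we use the identity
$$\mathrm{St}=\sum_Q\epsilon_Q\operatorname{Ind}_{Q(k)}^{H(k)}1,\qquad\epsilon_Q=(-1)^{\text{semisimple rank of }Q}.\tag{4}$$
It shows that $\mathrm{St}$ occurs in $\Delta^\circ$ with multiplicity $\dim\Delta^{Q_0}>0$. ∎

## 7. Vanishing of constant terms

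We return to the curve. Choose an admissible pair at each $s\in S$, and conjugate so that $\mathfrak A_s\subset M_n(\mathfrak o_s)$. Choose $r$ so that $\varepsilon^rM_n(\mathfrak o_s)\subset\operatorname{rad}\mathfrak A_s$ and $\lambda_s$ is trivial on $1+\varepsilon^rM_n(\mathfrak o_s)$, for all $s$. For a family $Q=(Q_s)$ of standard parabolic subgroups, put
$$B_Q=\prod_s\mathfrak A_{s,Q_s}/\varepsilon^rM_n(\mathfrak o_s),\qquad\lambda=\prod_s\lambda_s,\qquad\epsilon_Q=\prod_s\epsilon_{Q_s}.$$

Let $\mathrm{Bun}_Q^d$ be the stack of vector bundles of rank $n$ and degree $d$ with a trivialization over $rS$, modulo $\mathbf B_Q^\times$. For a $k_m$-point $x$, let $\operatorname{End}(x)$ be the algebra of endomorphisms of the bundle whose restriction to $rS$ lies in $B_{Q,m}$. Then $\operatorname{Aut}(x)=\operatorname{End}(x)^\times$. We call $x$ *relevant* if $\lambda_m$ is trivial on $\operatorname{Aut}(x)$. By Lemma 6, this depends only on the underlying geometric point.

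Let $\mathbb K$ be the function field of $X_m$, with adeles $\mathbb A$. Let $V^d_{Q,m}$ be the space of functions on the degree $d$ part of $GL_n(\mathbb K)\backslash GL_n(\mathbb A)$ that transform by $\lambda_m$ under $\prod_s\mathfrak A_{s,Q_s,m}^\times$ and are spherical outside $S$. By Weil's dictionary, this space is a product of lines, one for each isomorphism class of relevant $k_m$-points of $\mathrm{Bun}_Q^d$.

**Lemma 9.** *Every $\varphi\in V_{Q,m}^d$ is cuspidal.*

*Proof.* Let $\varphi_P$ be the constant term along the maximal parabolic with Levi factor $GL_{n'}\times GL_{n-n'}$. For $a\in k_m^\times$, put $z=\operatorname{diag}(a1_{n'},1_{n-n'})$. Left translation by $z$ fixes $\varphi_P$, since $z$ is rational. Left translation by the component of $z$ outside $S$ also fixes it, by the Iwasawa decomposition.

By Theorem 4(a), the $GL_n(F_{s,m})$-module generated by $\varphi_P$ lies in the block of $R_s$. The characters of $k_m^\times$ that occur in left translation of $\varphi_P$ by $z_s$ occur in the Jacquet module of this module. So they have the form $\delta(R'_s)\circ N_{k_m/k}$, with $R'_s\subset R_s$ of dimension $n'$. By general position, no product of such characters over $S$ is trivial. Hence $\varphi_P=0$. ∎

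**Lemma 10.** *For fixed $d$, the bundles underlying relevant points lie in a bounded family that does not depend on $m$.*

*Proof.* This is Harder's argument. Let $E'\subset E$ be a step of the Harder–Narasimhan filtration at which the slope drops by more than $2g-2+r|S|$. Then
$$H^1\big(X_m,\mathcal Hom(E/E',E')(-rS)\big)=0.$$
So at any point with underlying bundle $E$, a function in $V^d_{Q,m}$ equals its constant term along the corresponding parabolic. It vanishes there by Lemma 9. Thus the point is not relevant. ∎

A sheaf $\mathcal F\in\mathcal E$ fixed by $\mathrm{Fr}^m$ has a Weil structure over $k_m$, unique up to a scalar. By Lafforgue's theorem [La], a suitable choice corresponds to a unitary cuspidal representation $\Pi$ of $GL_n(\mathbb A)$. The correspondence is compatible with the local one, and the components $\Pi_s$ are tempered. Put
$$w_Q(\mathcal F)=\prod_s\dim\mathrm{St}_{\Pi_s}^{Q_s}.$$
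This depends only on the Jordan types of the local monodromies of $\mathcal F$.

**Lemma 11.** *For every $d$ we have $\dim V_{Q,m}^d=\sum_{\mathcal F}w_Q(\mathcal F)$, where $\mathcal F$ runs over the elements of $\mathcal E$ fixed by $\mathrm{Fr}^m$.*

*Proof.* Fix an idele $z$ of degree one. We identify $V=\bigoplus_{d\bmod n}V^d_{Q,m}$ with a space of functions invariant under the central element $z$. By Lemmas 9 and 10, it is a finite-dimensional space of cusp forms.

By multiplicity one, $V=\bigoplus_\Pi\bigotimes_s\Pi_s^{Q_s}$. The sum runs over the cuspidal $\Pi$ that are unramified outside $S$ and whose central character is trivial on $z$. By Theorem 4(a), we need only those $\Pi$ whose components $\Pi_s$ lie in the blocks of the $R_s$.

The Weil sheaf attached to such a $\Pi$ is geometrically irreducible. Otherwise, over some $k_{mj}$ it would have a subsheaf of rank $n'$ with $0<n'<n$. The determinant of this subsheaf is an idele class character, hence trivial on the constants. This contradicts general position.

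So each $\mathcal F$ accounts for exactly $n$ representations $\Pi$. By Theorem 4(b), each contributes $w_Q(\mathcal F)$ to $\dim V$. They are permuted simply transitively by twisting with $\zeta^{\deg\det}$, where $\zeta^n=1$. For $\zeta\ne1$, multiplication by this function therefore has trace zero on $V$. Hence the $n$ spaces $V^d_{Q,m}$ have the same dimension. ∎

## 8. Proof of the main theorem

**Parts (a) and (b).** By Lemma 10, the relevant points of $\mathrm{Bun}_Q^0$ lie in an open substack $[Y/\Gamma]$. Here $Y$ is a variety over $k$ and $\Gamma=GL_N\times\mathbf B_Q^\times$ for some $N$. The stabilizers $\Gamma_y$ are unit groups of algebras, hence connected.

Pull $\mathcal L$ back to $\Gamma$. By Lemma 6, a point $y$ is relevant exactly when $\mathcal L$ is geometrically trivial on $\Gamma_y$. Equivalently,
$$H_c^{2\dim\Gamma_y}(\Gamma_y,\mathcal L)\ne0.$$
These cohomology groups are the stalks of constructible sheaves on $Y$. So the relevant points form a $\Gamma$-stable constructible subset, defined over $k$.

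By Rosenlicht's theorem, this subset is a finite disjoint union of $\Gamma$-stable locally closed subvarieties that have geometric quotients. Let $Z_Q$ be the disjoint union of the quotients. Since $\Gamma$ and all stabilizers are connected, Lang's theorem identifies $Z_Q(k_m)$ with the set of isomorphism classes of relevant $k_m$-points. Lemma 11 now gives
$$|Z_Q(k_m)|=\sum_{\mathcal F}w_Q(\mathcal F).\tag{5}$$

The Steinberg representation occurs once in each $\mathrm{St}_{\Pi_s}$. So (4) gives $\sum_Q\epsilon_Qw_Q(\mathcal F)=1$, and (a) follows from (5).

The matrix of the numbers $w_Q(\mathcal F)$ is indexed by Jordan types and by the types of the Levi factors of $Q$. It is a tensor product of matrices of scalar products $\langle e_\mu,h_\nu\rangle$ of elementary and complete symmetric functions. Thus it is independent of $m$ and invertible over $\mathbb Z$. Inverting (5) proves (b).

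**Part (c).** Put
$$\sigma_m=\bigotimes_s\operatorname{Ind}_{\mathfrak A_{s,m}^\times}^{GL_n(\mathfrak o_{s,m})}(\lambda_{s,m}\otimes\mathrm{St}).$$
By (4), (5) and Mackey's formula,
$$N(m)=\sum_E\dim\sigma_m^{\operatorname{Aut}E}.$$
Here $E$ runs over the degree zero bundles on $X_m$ in a fixed bounded open family. The volume computation in Section 6 gives
$$\dim\sigma_m=q^{m(D-n^2(g-1)-1)}(1+O(q^{-m})).$$

Scalars act trivially on $\sigma_m$, because $\prod_s\delta(R_s)=1$. So each bundle with only scalar endomorphisms contributes $\dim\sigma_m$. These bundles form a nonempty open substack of an irreducible stack of dimension $n^2(g-1)$. By the Lang–Weil estimate, there are $q^{m(n^2(g-1)+1)}(1+O(q^{-m/2}))$ of them.

Every other bundle contributes at most $\dim\sigma_m$. The number of such bundles is at most twice the groupoid cardinality of the pairs $(E,u)$, where $u$ is a nonscalar endomorphism. Pairs with $u$ nilpotent, and with given ranks $r_j$ of $\ker u^j/\ker u^{j-1}$, form a stack of dimension $(g-1)\sum r_j^2$ [Sc]. Decompose a general nonscalar $u$ into generalized eigenspaces. The resulting strata have dimension at most $(g-1)\sum_{j=1}^t r_j^2+t$, for partitions $(r_j)$ of $n$ with $t\ge2$ parts. Since $\sum r_j^2\le n^2-t(t-1)$ and $g\geq2$, this is at most $n^2(g-1)$. So these bundles number $O(q^{mn^2(g-1)})$, and (c) follows. ∎

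## 9. Equality of two counts

Suppose now that each $R_s$ is a sum of characters $\theta_{s,1},\dots,\theta_{s,n}$. Suppose also that all ratios $\theta_{s,i}/\theta_{s,j}$ with $i\ne j$ have the same conductor $r_s\ge1$. For $r_s\geq2$ this is, up to a twist, the generic situation of [Lu] and [Ki].

At one point $s$, put $r'=\lfloor r_s/2\rfloor$ and $r''=\lceil r_s/2\rceil$. There are two evident admissible pairs. Both have the character
$$\lambda(y)=\theta_1(\det y)\prod_i(\theta_i/\theta_1)(y_{ii}).$$
In the first order, the entries below the diagonal are divisible by $\varepsilon^{r_s}$. In the second, the entries above the diagonal are divisible by $\varepsilon^{r'}$, and those below it by $\varepsilon^{r''}$. Inducing $\mathcal L$ from the two unit groups gives the complexes of Lusztig and of Gérardin that are compared in [Ki]. By Theorem 4, either pair computes $N(m)$. We use the second, and denote its order by $\mathfrak B_s$.

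Fix a nontrivial character $\psi$ of $k$. Choose differentials $\alpha_{s,i}$ on $F_s$, with poles of order at most $r_s$, such that
$$(\theta_{s,i}/\theta_{s,1})(1+y)=\psi(\operatorname{Res}\alpha_{s,i}y)\qquad(y\in\varepsilon^{r''}\mathfrak o_s).$$
This leaves their residues free. We assume that the sum of all the residues is zero, and that no sum over $n'$ indices at each point is zero for $0<n'<n$. This can be arranged when $q$ is large.

Let $\mathcal M$ be the stack of pairs $(x,\Phi)$ of the following kind. The point $x$ is a degree zero bundle with $\mathfrak B_s$-structures. The meromorphic Higgs field $\Phi$ is regular outside $S$ and satisfies
$$\Phi\in\operatorname{diag}(\alpha_{s,1},\dots,\alpha_{s,n})+\mathfrak B_s^\perp\qquad(s\in S).$$
The complement is taken for the pairing $\operatorname{Res}\operatorname{tr}$.

**Theorem 12.** *Suppose that $R$ is split and in general position, and that $\prod_s\delta(R_s)=1$. Then, with $\#$ denoting groupoid cardinality,*
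$$N(m)=q^{-mD}(q^m-1)\,\#\mathcal M(k_m).$$

The tame counterpart of this formula is due to H. Yu [Y3]. The counting argument below goes back to [CV] and [Sc].

*Proof.* For $u\in\operatorname{End}(x)$, put $L(u)=\sum_{s,i}\operatorname{Res}(\alpha_{s,i}u_{ii})$. By Serre duality, a field $\Phi$ exists on $x$ if and only if $L=0$. In that case the fields form a torsor under the dual of $H^1(\mathcal End(x))$. We claim that $L=0$ exactly when $x$ is relevant.

Both conditions are insensitive to extension of scalars. A nontrivial idempotent $e\in\operatorname{End}(x)$ violates both. Indeed, at each $s$ it is conjugate in $\mathfrak B_s$ to a diagonal idempotent, of a rank $n'$ independent of $s$. So $L(e)\ne0$, and $\lambda_m$ is nontrivial on the elements $1+(a-1)e$ by general position. We may therefore assume that $\operatorname{End}(x)=k_m\oplus\mathfrak n$ with $\mathfrak n$ nilpotent. Both conditions hold on scalars.

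The diagonal entries of a nilpotent element $u\in\mathfrak B_{s,m}$ are divisible by $\varepsilon^{r''}$. For if their least valuation were $j<r''$, then $\varepsilon^{-j}u$ would reduce to a triangular matrix with a nonzero diagonal entry. Hence
$$\lambda_m(1+u)=\psi(\operatorname{Tr}_{k_m/k}L(u))\qquad(u\in\mathfrak n).$$
Since $L$ is $k_m$-linear, the claim follows.

Let $h^i=\dim H^i(\mathcal End(x))$. A relevant point contributes
$$\frac{q^{mh^1}}{(q^m-1)\,q^{m(h^0-1)}}$$
to $\#\mathcal M(k_m)$. By Riemann–Roch, $h^1-h^0+1=D$. By (5), there are $N(m)$ relevant points. ∎

## References

[AP] A.-M. Aubert, R. Plymen, *Plancherel measure for GL(n,F) and GL(m,D): explicit formulas and Bernstein decomposition*, J. Number Theory 112 (2005).

[BC] R. Bezrukavnikov, C. Chan, *Generic character sheaves on parahoric subgroups*, arXiv:2401.07189.

[BHK] C. Bushnell, G. Henniart, P. Kutzko, *Local Rankin–Selberg convolutions for $GL_n$: explicit conductor formula*, J. Amer. Math. Soc. 11 (1998).

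[BK1] C. Bushnell, P. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129 (1993).

[BK2] C. Bushnell, P. Kutzko, *Smooth representations of reductive p-adic groups: structure theory via types*, Proc. London Math. Soc. 77 (1998).

[BK3] C. Bushnell, P. Kutzko, *Semisimple types in $GL_n$*, Compositio Math. 119 (1999).

[Bo] M. Boyarchenko, *Base change maps for unipotent algebra groups*, preprint (2006).

[CV] W. Crawley-Boevey, M. Van den Bergh, *Absolutely indecomposable representations and Kac–Moody Lie algebras*, Invent. Math. 155 (2004).

[De] P. Deligne, *Comptage de faisceaux l-adiques*, Astérisque 369 (2015).

[DF] P. Deligne, Y. Flicker, *Counting local systems with principal unipotent local monodromy*, Ann. of Math. 178 (2013).

[Dr] V. Drinfeld, *The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field*, Funct. Anal. Appl. 15 (1981).

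[Ge] P. Gérardin, *Construction de séries discrètes p-adiques*, Lecture Notes in Math. 462 (1975).

[Ha] Z. Halasi, *On the characters and commutators of finite algebra groups*, J. Algebra 275 (2004).

[HII] K. Hiraga, A. Ichino, T. Ikeda, *Formal degrees and adjoint γ-factors*, J. Amer. Math. Soc. 21 (2008).

[HL] G. Henniart, B. Lemaire, *Changement de base et induction automorphe pour $GL_n$ en caractéristique non nulle*, Mém. Soc. Math. Fr. 124 (2011).

[HLo] G. Henniart, L. Lomelí, *Uniqueness of Rankin–Selberg products*, J. Number Theory 133 (2013).

[HNY] J. Heinloth, B. C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013).

[Ki] D. Kim, *A comparison of two complexes*, arXiv preprint (2016).

[Ko] R. Kottwitz, *Base change for unit elements of Hecke algebras*, Compositio Math. 60 (1986).

[La] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

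[Le] B. Lemaire, *Intégrabilité locale des caractères tordus de $GL_n(D)$*, J. reine angew. Math. 566 (2004).

[LRS] G. Laumon, M. Rapoport, U. Stuhler, *$\mathcal D$-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).

[Lu] G. Lusztig, *Generic character sheaves on groups over $k[\epsilon]/(\epsilon^r)$*, Contemp. Math. 683 (2017).

[Sc] O. Schiffmann, *Indecomposable vector bundles and stable Higgs bundles over smooth projective curves*, Ann. of Math. 183 (2016).

[Va] L. Vaserstein, *On the Whitehead determinant for semi-local rings*, J. Algebra 283 (2005).

[Y1] H. Yu, *Comptage des systèmes locaux ℓ-adiques sur une courbe*, Ann. of Math. 197 (2023).

[Y2] H. Yu, *Rank 2 ℓ-adic local systems and Higgs bundles over a curve*, arXiv preprint (2023).

[Y3] H. Yu, *ℓ-adic local systems and Higgs bundles: the generic case*, arXiv preprint (2023).
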